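# The word problem for free orthomodular lattices is unsolvable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equational theory of orthomodular lattices is undecidable, already in three variables. Hence orthomodular quantum logic is undecidable, and the variety of orthomodular lattices is not generated by its finite members. The main step is a forcing theorem. Any finite system of relations that holds among subspaces of a finite-dimensional inner product space over a skew field can be made to hold identically, on an interval, by substituting terms. The original solution survives in a suitable orthomodular lattice.

## 1. Introduction

An *orthomodular lattice* (OML) is a bounded lattice with an order-reversing involution $x\mapsto x'$ such that $x\wedge x'=0$ and
$$x\le y\ \Longrightarrow\ y=x\vee(x'\wedge y).$$
The *free word problem* asks for an algorithm that decides which equations hold in all OMLs. It is equivalent to the decision problem for orthomodular quantum logic. It is Problem 3 in the survey of Harding and Wang [HW], and is also recorded as open in [FS] and [To]. A positive solution was announced in [K2], but the argument is regarded as having a gap [HW, §4].

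### Previous results

- The free OML on two generators has 96 elements [K1]. Harding [Ha] proved that the free OML on three generators contains the free OML on countably many generators.
- The free word problem is solvable for ortholattices (Bruns [Br]). It is unsolvable for modular lattices (Freese [Fre], Herrmann [H1]).
- The full first-order theory of OMLs is undecidable (Sherif [Sh]).
- Roddy [Ro] constructed a finitely presented *modular* ortholattice with unsolvable word problem, and varieties of modular ortholattices with undecidable equational theory.
- The quasi-equations valid in all finite-dimensional complex Hilbert lattices are undecidable, although the equations are decidable (Herrmann [H2]). The quasi-equations of an infinite-dimensional Hilbert lattice are undecidable (Fritz [Fri]).

The encodings in the last two items use modularity or Hilbert space structure, so they do not apply to the variety of all OMLs. The recent preprint [Hi] treats the separate problem of embedding OMLs into complete ones.

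### New results

**Theorem A.** *There is an OML $K$ of finite height such that every class of OMLs containing $K$ has an undecidable equational theory. In particular, the equational theories of all OMLs, of complete OMLs, and of OMLs of finite height are undecidable.*

**Corollary B.**

1. *The free OML on $n$ generators has solvable word problem if and only if $n\le 2$.*
2. *Orthomodular logic, that is, the set of terms $t$ such that $t=1$ holds in all OMLs, is undecidable, already in three variables.*
3. *Some equation holds in every finite OML but fails in $K$. Thus orthomodular logic lacks the finite model property.*
4. *The equational theory of the residuated ortholattices of [FS] is undecidable.*

Both follow from a general theorem. For an element $u$ of an OML $L$, let $L|u$ be the interval $[0,u]$ with orthocomplement $x\mapsto u\wedge x'$. It is again an OML.

A *positive $\ast$-field* is a division ring $D$ with an involution such that $\sum d_i^*d_i=0$ implies that all $d_i=0$. It has characteristic zero. We regard $D^n$ as a right vector space with the form $\langle x,y\rangle=\sum x_i^*y_i$. Its subspaces form an OML $L(D^n)$.

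**Theorem C (forcing).** *Let $D$ be a positive $\ast$-field. Let $R$ be a finite set of ortholattice equations in $x_1,\dots,x_k$, with a solution $U_1,\dots,U_k$ in $L(D^n)$. Then there are terms $u,t_1,\dots,t_k$ in a finite set $Y$ of variables such that:*

1. *For every assignment of $Y$ in any OML $L$, the elements $t_1,\dots,t_k$ lie below $u$ and satisfy $R$ in $L|u$.*
2. *For some assignment of $Y$ in an OML $K$ of finite height, there is an isomorphism $K|u\cong L(D^n)$ taking each $t_j$ to $U_j$.*

### Method and credits

One step of the proof resembles the construction of Isbell adjunctions from two-variable adjunctions by Shen and Tang [ST]. Given a pairing $\circledast$ with residual $\searrow$, their formula
$$(\varphi^{\downarrow}\lambda)a=\bigwedge_b\ \lambda b\searrow\varphi(a,b)$$
gives the greatest solution $\mu$ of the system $\lambda b\circledast\mu a\le\varphi(a,b)$. The coefficients and the unknowns may lie in different lattices.

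Here the analogue of $\circledast$ is the evaluation of residuated maps on elements of an OML. For composites of Sasaki projections the residuals are terms, so the greatest solution of a finite system is a term. Hypotheses of this form can therefore be eliminated by substitution. We prove this directly in Lemma 3. The main work is to express arbitrary relations by hypotheses that can be eliminated.

The overall plan is modelled on Freese [Fre]: force relations by terms, and obtain a countermodel by gluing geometries along two-dimensional intervals. The gluing used here is Greechie's [Gr]. Skew fields with involution were used for word problems by Roddy [Ro].

Apart from textbook group theory, Theorem A depends on one external result, the theorem of Jaikin-Zapirain and López-Álvarez stated in §5.

## 2. Sasaki projections

Write $x\perp y$ for $x\le y'$. The *Sasaki projection* onto $p$ is
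$$\phi_p(x)=p\wedge(p'\vee x).$$
Orthomodularity gives $\phi_p(x)=x$ for $x\le p$, and $p'\vee\phi_p(x)=p'\vee x$ for all $x$.

A *Sasaki word* is a composite $W=\phi_{p_1}\cdots\phi_{p_k}$. We write $W^*=\phi_{p_k}\cdots\phi_{p_1}$. The calculus of these maps goes back to Foulis [Fo]. We include proofs of what we use.

**Lemma 1.** *The following hold in every OML.*

(a) *$W(x)\perp y$ if and only if $x\perp W^*(y)$. Thus $W$ has the right adjoint $c\mapsto W^*(c')'$, and preserves $0$ and joins.*

(b) *If $p\le q$, then $\phi_p\phi_q=\phi_p$. If $\phi_p(q)\le q$, then $\phi_p\phi_q=\phi_q\phi_p$.*

(c) *If $p\perp q$, then each of $\phi_p(x)$, $\phi_q(x)$, $\phi_{p\vee q}(x)$ lies below the join of the other two.*

*Proof.* (a) If $\phi_p(x)\le y'$, then
$$x\le p'\vee\phi_p(x)\le p'\vee(p\wedge y')=\phi_p(y)'.$$
The converse follows by symmetry, and the statement for words by induction. Note that (a) shows that $W_1=W_2$ as maps implies $W_1^*=W_2^*$.

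(b) If $p\le q$, then $\phi_q\phi_p=\phi_p$. Applying $*$ gives the first claim.

Now suppose $\phi_p(q)\le q$, and put $r=p\wedge q$. All values of $\phi_p\phi_q$ lie below $r$, so
$$\phi_p\phi_q=\phi_r\phi_p\phi_q=\phi_r.$$
Applying $*$ gives $\phi_q\phi_p=\phi_r$.

(c) Put $s=\phi_p(x)$, $t=\phi_q(x)$ and $y=\phi_{p\vee q}(x)$. By (b), $\phi_p(y)=s$ and $\phi_q(y)=t$. The five elements
$$s,\quad t,\quad p\wedge s',\quad q\wedge t',\quad (p\vee q)'$$
are pairwise orthogonal and have join $1$. Since $\phi_p(y)\perp p\wedge s'$, part (a) gives $y\perp p\wedge s'$. Likewise $y\perp q\wedge t'$, and clearly $y\perp(p\vee q)'$. Hence $y\le s\vee t$.

Put $t_0=(y\vee s)\wedge s'$. Then $y\vee s=s\vee t_0$ and $t_0\le(s\vee t)\wedge s'=t\le q$. Therefore
$$t=\phi_q(y)\le\phi_q(s)\vee\phi_q(t_0)=t_0\le y\vee s.$$
Symmetrically, $s\le y\vee t$. ∎

**Lemma 2.** *Let $W$ be a Sasaki word.*

(a) *If $p\perp q$ and one of $W\phi_p(x)$, $W\phi_q(x)$, $W\phi_{p\vee q}(x)$ is $0$, then the other two are equal. In particular, $W\phi_{p'}(x)=0$ implies $W\phi_p(x)=W(x)$.*

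(b) *Let $(p_\alpha)_{\alpha\in S}$ be a finite pairwise orthogonal family with join $p$. If $W\phi_p(x)=0$, then for each $\alpha\in S$,*
$$W\phi_{p_\alpha}(x)\le\bigvee_{\beta\in S\setminus\{\alpha\}}W\phi_{p_\beta}(x).$$

*Proof.* For (a), apply $W$ to the inequalities of Lemma 1(c).

For (b), let $q=\bigvee_{\beta\ne\alpha}p_\beta$. Part (a) gives $W\phi_{p_\alpha}(x)=W\phi_q(x)$. Induction using Lemma 1(c) gives $\phi_q(x)\le\bigvee_{\beta\ne\alpha}\phi_{p_\beta}(x)$. Now apply $W$. ∎

**Lemma 3 (elimination of hypotheses).** *Consider finitely many conditions on an element $m$, of the forms*
$$W_i(m)=0,\qquad S_j(m)\perp T_j(m),$$
*where $W_i,S_j,T_j$ are Sasaki words whose parameters do not depend on $m$. Put*
$$\tau(y)=y\wedge\bigwedge_i W_i^*(1)'\wedge\bigwedge_j\bigl(S_j^*T_j(y)\bigr)'.$$
*Then $\tau(y)$ satisfies the conditions for every $y$. If $y$ already satisfies them, then $\tau(y)=y$.*

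*Proof.* By Lemma 1(a), $m\le W_i^*(1)'$ is equivalent to $W_i(m)=0$, and $m\le(S_j^*T_j(y))'$ is equivalent to $S_j(m)\perp T_j(y)$. For $m=\tau(y)$ we also have $T_j(m)\le T_j(y)$. Both assertions follow. ∎

## 3. Pasting

The next lemma is a form of Greechie's paste construction [Gr].

**Lemma 4.** *Let $A,B$ be OMLs, let $a\in A\setminus\{1\}$ and $b\in B\setminus\{1\}$, and let $\theta:A|a\to B|b$ be an isomorphism. There is an OML $K=A\cup B$ that contains $A$ and $B$ as subalgebras and in which each $x\le a$ is identified with $\theta(x)$. Moreover:*

- *If $z\in A$ and $a'\not\le z$, then $K|z=A|z$.*
- *If $A$ and $B$ have finite height, so does $K$.*

*Proof.* The disjoint union $S=[0,a]\cup[a',1]$ is a subalgebra of $A$. The rule $x'\mapsto\theta(x)'$ extends $\theta$ to an isomorphism of $S$ with $[0,b]\cup[b',1]$. Identify these subalgebras, so that $A\cap B=S$. Call $A$ and $B$ the *parts* of $K=A\cup B$.

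Declare $x\le y$ if this holds in a common part, or if there is $s\in S$ with $x\le s$ in one part and $s\le y$ in the other. Since the two orders agree on $S$, this is a partial order that restricts to the given orders. The two orthocomplementations combine to an order-reversing involution.

Every $x\in K$ has a least upper bound $\bar x$ in $S$. It is $x$ if $x\in S$. Otherwise it is $x\vee a'$, computed in the part containing $x$.

We check that joins exist.

- Let $x,y\in A$. An upper bound of $x,y$ in $B$ lies above $\bar x$ and $\bar y$, hence above $\bar x\vee\bar y\in S$, hence above $x\vee_A y$. So $x\vee_A y$ is the join in $K$. The same argument applies to $x,y\in B$.
- Let $x\in A\setminus S$ and $y\in B\setminus S$. A common upper bound lies above $\bar x$ or above $\bar y$. It is therefore above $a'$ and belongs to $S$. So the join is $\bar x\vee\bar y$.

Thus $K$ is an ortholattice with both parts as subalgebras.

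For orthomodularity it suffices to show that $x\le y$ and $x'\wedge y=0$ imply $x=y$. This holds if $x,y$ lie in a common part. If $x\le s\le y$ with $s\in S$, then $x'\wedge s=0$. Hence $x=s$, and again $x,y$ lie in a common part.

Finally, if $y\in B\setminus S$ lies below $z\in A$, then $a'\le\bar y\le z$. This proves the claim about intervals. Every chain in $K$ is the union of a chain in $A$ and a chain in $B$, which proves the claim about height. ∎

Let $D$ be a positive $\ast$-field. For a subspace $U$ of $D^n$, let $\pi_U$ be the orthogonal projection onto $U$. In $L(D^n)$ we have
$$\phi_U(X)=U\cap(U^\perp+X)=\pi_U(X).\tag{1}$$

We call subspaces of dimension one and two *lines* and *planes*. The OML of subspaces of a plane consists of $0$, the plane, and $|D|$ lines, which are grouped into orthogonal pairs. Any bijection between the lines of two planes that respects the pairs gives an isomorphism of these OMLs.

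**Lemma 5.** *Let $A$ be an OML and let $a\ne1$ be an element such that $A|a$ is isomorphic to the subspace OML of a plane over $D$. Let $e,v,\ell\le a$ be atoms from three different orthogonal pairs. Then $A$ has an extension $K$, obtained by pasting along $a$ as in Lemma 4 with $B=L(D^3)$, that contains an element $q\perp e$ with*
$$\phi_\ell\phi_{e\vee q}(v)=0,\qquad \phi_\ell\phi_{q'}(v)=0.$$

*Proof.* Let $b$ be the plane $\{(x,y,y):x,y\in D\}$. Its lines
$$e_0=(1,0,0)D,\qquad v_0=(1,1,1)D,\qquad \ell_0=(-1,1,1)D$$
are distinct and pairwise non-orthogonal. So some isomorphism $A|a\to B|b$ takes $e,v,\ell$ to $e_0,v_0,\ell_0$. Paste along it, and put $q=(0,1,0)D$.

Computing in the subalgebra $B$, we get
$$\phi_{e\vee q}(v)=(1,1,0)D,\qquad \phi_{q'}(v)=(1,0,1)D.$$
Both lines are orthogonal to $\ell_0$. ∎

These are the vectors of the three-box paradox of Aharonov and Vaidman [AV].

## 4. Proof of Theorem C

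Write $V=D^n$.

### Step 1. Reduction to a configuration of lines

Rewrite $R$ using only $\vee$, $'$ and $0$. Let $\mathcal U$ be the finite set consisting of $V$, the $U_j$, the values of all subterms of $R$ at the given solution, and the orthocomplements of all these subspaces. Choose distinct lines $\Lambda_1,\dots,\Lambda_N$ in $V$ such that each member of $\mathcal U$ is spanned by the $\Lambda_i$ it contains.

A *circuit* is a minimal set $C\subseteq\{1,\dots,N\}$ whose lines are linearly dependent. Call elements $z_1,\dots,z_N$ of an OML $L$ *admissible* if:

- **(A1)** $z_i\perp z_j$ whenever $\Lambda_i\perp\Lambda_j$;
- **(A2)** $z_i\le\bigvee_{j\in C\setminus\{i\}}z_j$ for every circuit $C$ and every $i\in C$.

For an admissible family and a subspace $U\subseteq V$, put
$$z(U)=\bigvee\{z_i:\Lambda_i\subseteq U\}.$$

If $\Lambda_i\subseteq\sum_{j\in J}\Lambda_j$, then either $i\in J$ or there is a circuit $C$ with $i\in C\subseteq J\cup\{i\}$. In both cases $z_i\le\bigvee_{j\in J}z_j$. Hence
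$$z(U+X)=z(U)\vee z(X)\qquad(U,X\in\mathcal U).$$
In particular $z(U)\vee z(U^\perp)=z(V)$. Also $z(U)\perp z(U^\perp)$ by (A1). Orthomodularity now gives
$$z(U^\perp)=z(V)\wedge z(U)'\qquad(U\in\mathcal U).$$

Since $z(0)=0$, induction on subterms shows that $z(U_1),\dots,z(U_k)$ satisfy $R$ in $L|z(V)$.

It therefore suffices to construct:

- terms $z_1,\dots,z_N$ that are admissible under every assignment in every OML;
- an OML $K$ of finite height, with an element $V$ such that $K|V=L(V)$, and an assignment in $K$ under which $z_i=\Lambda_i$.

We then take $u=z(V)$ and $t_j=z(U_j)$.

### Step 2. The terms

Let
$$I=\{1,\dots,N\}\ \sqcup\ \{(C,i):C\text{ a circuit},\ i\in C\},$$
and order $I$ linearly. For a circuit $C$, put $S_C=\{(C,i):i\in C\}$. A *link* is an ordered pair $(\alpha,\beta)$ such that $\{\alpha,\beta\}=\{i,(C,i)\}$ for some circuit $C$ and some $i\in C$. The reverse of a link is again a link.

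The set $Y$ consists of variables $y$ and $d$, a variable $y_\alpha$ for each $\alpha\in I$, and variables $y_{\alpha\beta}$ and $\ell_{\alpha\beta}$ for each link. Define
$$p_\alpha=y_\alpha\wedge\bigwedge_{\gamma<\alpha}y_\gamma',\qquad
p_S=\bigvee_{\alpha\in S}p_\alpha,\qquad
q_{\alpha\beta}=y_{\alpha\beta}\wedge p_\alpha'.$$
Under every assignment the $p_\alpha$ are pairwise orthogonal and $q_{\alpha\beta}\perp p_\alpha$. Put
$$F_S=\phi_d\phi_{p_S},\qquad F_\alpha=F_{\{\alpha\}}.$$

Consider the following conditions on an element $m$. The last two are imposed for every link $(\alpha,\beta)$, with the abbreviations $e=p_\alpha$, $h=p_\alpha\vee p_\beta$, $\ell=\ell_{\alpha\beta}$ and $q=q_{\alpha\beta}$.

- **(C1)** $F_i(m)\perp F_j(m)$ whenever $\Lambda_i\perp\Lambda_j$.
- **(C2)** $F_{S_C}(m)=0$ for every circuit $C$.
- **(C3)** $\phi_d\phi_{\ell'}\phi_e(m)=0$ and $\phi_d\phi_{\ell'}\phi_h(m)=0$.
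- **(C4)** $\phi_\ell\phi_{e\vee q}\phi_h(m)=0$ and $\phi_\ell\phi_{q'}\phi_h(m)=0$.

All of them have the form required in Lemma 3. Let $m=\tau(y)$ be the term provided by that lemma, and define
$$z_i=F_i(m)\qquad(1\le i\le N).$$

### Step 3. The terms are always admissible

Fix any assignment in any OML. By Lemma 3, $m$ satisfies (C1)–(C4). Condition (C1) is exactly (A1).

Let $(\alpha,\beta)$ be a link, and put $v=\phi_h(m)$. Then $\phi_e(m)=\phi_e(v)$ by Lemma 1(b). By (C4) and two applications of Lemma 2(a),
$$\phi_\ell\phi_e(v)=\phi_\ell\phi_q(v)=\phi_\ell(v).$$
By (C3) and Lemma 2(a),
$$\phi_d\phi_e(v)=\phi_d\phi_\ell\phi_e(v),\qquad \phi_d\phi_\ell(v)=\phi_d(v).$$
Combining these equalities gives
$$F_\alpha(m)=\phi_d(v)=F_{\{\alpha,\beta\}}(m).$$
The reverse link gives the same value for $F_\beta(m)$. Therefore
$$F_{(C,i)}(m)=F_i(m)=z_i\qquad\text{for every circuit $C$ and every } i\in C.$$
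Now (A2) follows from (C2) and Lemma 2(b), applied with $W=\phi_d$ and $S=S_C$.

### Step 4. The model

**Vectors.** For each $i$ choose a vector $c_i$ spanning $\Lambda_i$. For each circuit $C$ choose nonzero vectors $c_{(C,i)}\in\Lambda_i$, for $i\in C$, whose sum is zero.

We next find a space $H=D^M$, containing $V$ as its first $n$ coordinates, and pairwise orthogonal vectors $r_\alpha\in H$ with
$$\pi_V(r_\alpha)=c_\alpha\qquad(\alpha\in I).$$
To do so, add one coordinate for each pair $\alpha<\beta$. In that coordinate give $r_\alpha$ the entry $1$, give $r_\beta$ the entry $-\langle c_\alpha,c_\beta\rangle$, and give every other $r_\gamma$ the entry $0$. Add further zero coordinates so that $M\ge n+5$.

**Planes.** For a link $(\alpha,\beta)$ let $P=r_\alpha D+r_\beta D$. The vectors $c_\alpha,c_\beta$ are nonzero and span the same line. Hence
$$\kappa=P\cap V^\perp$$
is a line different from $r_\alpha D$ and $r_\beta D$. Put
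$$\ell=P\cap\kappa^\perp,\qquad v=(r_\alpha+r_\beta)D.$$
Then $\{r_\alpha D,r_\beta D\}$ and $\{\kappa,\ell\}$ are different orthogonal pairs in $P$, and $v$ does not belong to the first pair.

We can also arrange that $v\notin\{\kappa,\ell\}$ for all links. Multiply all the vectors $r_{(C,i)}$ and $c_{(C,i)}$ by a single positive integer $t$, leaving the $r_i$ and $c_i$ unchanged. This preserves all the properties above and does not change any $P$, $\kappa$ or $\ell$. Different values of $t$ give different lines $v$. Each link therefore excludes at most two values of $t$, and we choose a value that is not excluded.

**Pasting.** Start with $L(H)$ and apply Lemma 5 once for each link $(\alpha,\beta)$, with $a=P$, $e=r_\alpha D$, and the lines $v,\ell$ just defined.

For every such $P$ we have $\dim P^\perp=M-2>\max(n,2)$. So neither $V$ nor any plane of $H$ contains $P^\perp$. By Lemma 4, the intervals below $V$ and below all planes of $H$ are unchanged at every stage. In particular, each successive application of Lemma 5 is legitimate.

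We obtain an OML $K$ of finite height that contains $L(H)$ as a subalgebra and satisfies $K|V=L(V)$.

**The assignment.** Set
$$d=V,\qquad y_\alpha=r_\alpha D,\qquad y=\Bigl(\sum_{\alpha\in I}r_\alpha\Bigr)D.$$
For each link, assign to $\ell_{\alpha\beta}$ the line $\ell$ above, and to $y_{\alpha\beta}$ the element $q$ supplied by Lemma 5. Then $p_\alpha=y_\alpha$ and $q_{\alpha\beta}=y_{\alpha\beta}$. By (1),
$$\phi_{p_S}(y)=\Bigl(\sum_{\alpha\in S}r_\alpha\Bigr)D,\qquad
F_S(y)=\Bigl(\sum_{\alpha\in S}c_\alpha\Bigr)D.$$

We check that $y$ satisfies the four conditions.

- The formula for $F_S(y)$ gives (C1) and (C2).
- For a link we have $h=P$, so $\phi_e(y)$ and $\phi_h(y)$ lie in $P$. The projection $\pi_{\ell^\perp}$ maps $P$ into $\kappa\subseteq V^\perp$. This gives (C3).
- Since $\phi_h(y)=v$, Lemma 5 gives (C4).

By Lemma 3, $m=y$. Hence $z_i=F_i(y)=\Lambda_i$, as required in Step 1. This proves Theorem C. ∎

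## 5. Encoding a group

A group is *locally indicable* if each of its nontrivial finitely generated subgroups maps onto $\mathbb Z$.

**Theorem (Jaikin-Zapirain and López-Álvarez [JL, Theorem 1.1, §1.4 and §2.2]).** *Let $G$ be a countable locally indicable group. The $\ast$-regular closure of $\mathbb C[G]$ in the algebra $\mathcal U(G)$ of operators affiliated with its group von Neumann algebra is a division ring.*

This closure is a $\ast$-subring of $\mathcal U(G)$, and the involution of $\mathcal U(G)$ is positive definite [JL, §2.2]. Consequently **$G$ embeds in the multiplicative group of a positive $\ast$-field $D$, with $g^*=g^{-1}$ for all $g\in G$.** This is all we use.

**Lemma 6.** *There is a finitely presented locally indicable group with unsolvable word problem.*

*Proof.* We use standard constructions; see [LS, Chapter IV]. By the Novikov–Boone theorem there is a finitely presented group $\Gamma=\langle X\mid r_1,\dots,r_k\rangle$ with unsolvable word problem. Let $F$ be the free group on $X$.

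Mihailova's subgroup $M\le F\times F$ is generated by the elements $(x,x)$, for $x\in X$, and $(r_j,1)$. It contains $(w,1)$ exactly when $w=1$ in $\Gamma$. The HNN extension
$$G=\langle F\times F,\ t\mid t\text{ commutes with the generators of }M\rangle$$
is finitely presented. By Britton's lemma, $t$ commutes with $(w,1)$ exactly when $(w,1)\in M$. So $G$ has unsolvable word problem.

The kernel of the retraction $G\to F\times F$, $t\mapsto1$, meets every conjugate of $F\times F$ trivially. It therefore acts freely on the Bass–Serre tree and is free. Thus $G$ has a finite normal series with free quotients. Every nontrivial finitely generated subgroup of $G$ then maps onto a nontrivial free group, and hence onto $\mathbb Z$. ∎

Fix such a group $G$ and a positive $\ast$-field $D$ containing it as above. Present $G$ *as a monoid* by a finite alphabet $\Sigma$ and finitely many relations $r=1$. This is done by including the inverse letters and the cancellation relations.

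### The relations

Take a variable $x$ and two families of variables,
$$a_0,a_1,a_2,\ a_s\ (s\in\Sigma)\qquad\text{and}\qquad b_0,b_1,b_2,\ b_s\ (s\in\Sigma).$$
Define the Sasaki words
$$\lambda_s=\phi_{a_1}\phi_{a_0}\phi_{a_2}\phi_{a_s},\qquad
\rho_s=\phi_{b_1}\phi_{b_0}\phi_{b_2}\phi_{b_s}.$$
For a word $w=s_1\cdots s_k$ over $\Sigma$, put
$$\lambda_w=\lambda_{s_1}\cdots\lambda_{s_k},\qquad \rho_w=\rho_{s_k}\cdots\rho_{s_1}.$$
Let $R$ be the following finite set of relations, with inequalities written as equations.

- **(R1)** $\phi_a(b)\le b$ for every $a$ in the first family and every $b$ in the second.
- **(R2)** $\lambda_s(x)=\rho_s(x)$ for every $s\in\Sigma$.
- **(R3)** $\lambda_r(x)=x$ for every defining relator $r$.

**Lemma 7.** *If $w=1$ in $G$, then every solution of $R$ in any OML satisfies $\lambda_w(x)=x$.*

*Proof.* By (R1) and Lemma 1(b), every $\lambda_s$ commutes with every $\rho_t$. We claim that $\lambda_v(x)=\rho_v(x)$ for every word $v$. This follows by induction from (R2), since
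$$\lambda_v\lambda_s(x)=\lambda_v\rho_s(x)=\rho_s\lambda_v(x)=\rho_s\rho_v(x).$$
For a defining relator $r$, relation (R3) now gives
$$\lambda_r\lambda_v(x)=\lambda_r\rho_v(x)=\rho_v\lambda_r(x)=\rho_v(x)=\lambda_v(x).$$
Hence inserting or deleting a relator anywhere in $w$ does not change $\lambda_w(x)$. If $w=1$ in $G$, such moves take $w$ to the empty word. ∎

Relation (R2) imitates the familiar transfer of an operator across a maximally entangled state.

**Lemma 8.** *There is a solution of $R$ in $L(D^8)$ in which $\lambda_w(x)=x$ holds only if $w=1$ in $G$.*

*Proof.* Identify
$$D^8=D^2\otimes_{\mathbb Q}\mathbb Q^2\otimes_{\mathbb Q}\mathbb Q^2.$$
Let $e_{ij}$ and $f_{ij}$ be the matrix units acting on the second and third factors, respectively. On the first factor consider the unitary matrices
$$A_s=\operatorname{diag}(s,1),\qquad B_s=\operatorname{diag}(1,s^{-1}).$$
Assign to the variables the ranges of the following self-adjoint idempotents:
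$$
\begin{aligned}
&a_1:\ e_{11},&&a_2:\ e_{22},&&a_0:\ \tfrac12(1+e_{21}+e_{12}),&&a_s:\ \tfrac12(1+A_se_{21}+A_s^{-1}e_{12}),\\
&b_1:\ f_{11},&&b_2:\ f_{22},&&b_0:\ \tfrac12(1+f_{21}+f_{12}),&&b_s:\ \tfrac12(1+B_sf_{21}+B_s^{-1}f_{12}).
\end{aligned}
$$
Since $A_sB_t=B_tA_s$, each matrix in the first row commutes with each matrix in the second. By (1), this gives (R1).

Direct multiplication gives
$$\pi_{a_1}\pi_{a_0}\pi_{a_2}\pi_{a_s}\,e_{11}=\tfrac14A_se_{11},\qquad
\pi_{b_1}\pi_{b_0}\pi_{b_2}\pi_{b_s}\,f_{11}=\tfrac14B_sf_{11}.$$

For $g\in G$, let $X_g$ be the line spanned by $(g,1)\otimes(1,0)\otimes(1,0)$. Distinct elements of $G$ give distinct lines. Since scalars act on the right, $(g,s^{-1})D=(gs,1)D$. Therefore
$$\lambda_s(X_g)=X_{sg},\qquad \rho_s(X_g)=X_{gs}.$$
Assign $X_1$ to $x$. Then (R2) and (R3) hold. Moreover $\lambda_w(x)=X_w$, which equals $x$ only when $w=1$ in $G$. ∎

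## 6. Proofs of the main results

**Proof of Theorem A.** Apply Theorem C to the system $R$ of §5 and the solution in Lemma 8. This gives a fixed finite list of terms $u,t_1,\dots,t_k$ and a fixed OML $K$ of finite height.

For a word $w$ over $\Sigma$, form an equation $\varepsilon_w$ in the variables $Y$ as follows. Start with $\lambda_w(x)=x$. Replace its orthocomplementation by the operation $z\mapsto u\wedge z'$, and replace its variables by the corresponding terms $t_j$. The map $w\mapsto\varepsilon_w$ is computable.

If $w=1$ in $G$, then $\varepsilon_w$ holds in every OML $L$. This follows from Theorem C(1) and Lemma 7, applied in $L|u$.

If $w\ne1$ in $G$, then $\varepsilon_w$ fails in $K$. This follows from Theorem C(2) and Lemma 8.

Thus, for every class $\mathcal C$ of OMLs containing $K$,
$$\mathcal C\models\varepsilon_w\iff w=1\text{ in }G.$$
The right-hand side is undecidable. Finally, $K$ is complete because it has finite height. ∎

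**Proof of Corollary B.**

(1) Free OMLs on at most two generators are finite [K1]. By Harding's theorem [Ha], the free OML on $Y$ embeds in the free OML on three generators. Since $Y$ is finite, such an embedding is given by a fixed finite list of three-variable terms. Substituting them in $\varepsilon_w$ gives a three-variable equation that holds in all OMLs exactly when $w=1$ in $G$. This proves unsolvability for every $n\ge3$.

(2) In an OML, $s=t$ is equivalent to $(s\wedge t)\vee(s'\wedge t')=1$. Apply (1).

(3) The set of words equal to $1$ in $G$ is recursively enumerable. Suppose that $\varepsilon_w$ failed in some finite OML whenever $w\ne1$. Searching through finite OMLs would then enumerate the complementary set, and $G$ would have solvable word problem. Hence, for some $w\ne1$, the equation $\varepsilon_w$ holds in all finite OMLs. It fails in $K$.

(4) Fussner and St. John [FS] proved that decidability of the equational theory of residuated ortholattices implies decidability of the equational theory of OMLs. ∎

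The pasting in §3 does not preserve modularity. The argument therefore does not decide the corresponding problems for modular ortholattices or for the lattice of closed subspaces of an infinite-dimensional Hilbert space.
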